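\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{{\rm(\roman{enumi})}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bfh}{{\boldsymbol{h}}}
\newcommand{\bfone}{\boldsymbol{1}}
\newcommand{\sd}{\mathsf d}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[Geodesic distances and Gaussian bounds]{Geodesic Distances and Gaussian Heat Kernel Bounds on Some Infinitely Ramified Fractals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
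The $4N$-carpets are polygonal relatives of the Sierpinski carpet whose cells meet along Cantor sets. For all sufficiently large $N$, we prove that Brownian motion on the $4N$-carpet satisfies two-sided Gaussian heat kernel bounds after a time change by the energy measure of a harmonic map. The distance in these bounds is the geodesic distance based on the map. It is comparable to the intrinsic distance and quasisymmetric to the Euclidean one. Thus Kigami's theorem on the Sierpinski gasket extends to an infinite family of infinitely ramified fractals, and these fractals attain their conformal walk dimension.
\end{abstract}

\maketitle

\section{Introduction}

Let $(\cE,\cF)$ be a strong local Dirichlet form on a compact space $K$, and let $\bfh=(h_1,\dots,h_d)$ consist of continuous functions in $\cF$. The sum $\mu_{\la\bfh\ra}$ of their energy measures defines an intrinsic distance
\[
\sd_\bfh(x,y)=\sup\{f(y)-f(x)\mid f\in\cF\cap C(K),\ \mu_{\la f\ra}\le\mu_{\la\bfh\ra}\}.
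\]
There is also a geodesic distance $\rho_\bfh$, obtained by measuring the length of a curve in $K$ through its image under $\bfh$. Brownian motion on a fractal typically has sub-Gaussian behavior with respect to the Hausdorff measure. Kigami \cite{Ki08}, building on the work of Kusuoka \cite{Ku}, discovered that this behavior can be removed on the 2-dimensional Sierpinski gasket. If $\bfh$ is an orthonormal pair of harmonic functions, then the heat kernel on $L^2(K,\mu_{\la\bfh\ra})$ has two-sided Gaussian bounds in terms of $\rho_\bfh$. Kajino \cite{Ka} extended this to single harmonic functions and identified $\rho_\bfh$ with $\sd_\bfh$. Hino \cite{Hi} proved that $\rho_\bfh\le\sd_\bfh$ on finitely ramified spaces, with equality for a class of self-similar ones. He also pointed out that volume doubling cannot be expected even on the gaskets of higher level.

Kajino and Murugan \cite{KM} placed Kigami's theorem in a general setting. Under the elliptic Harnack inequality, they showed that the walk dimension can be brought arbitrarily close to $2$ by a time change and a quasisymmetric change of metric. Their \emph{attainment problem} asks when the value $2$ itself can be reached. They proved that it cannot be reached on the Vicsek set or on the Sierpinski gaskets of dimension at least $3$. The positive fractal example in their work is the 2-dimensional gasket. There, the proof of volume doubling rests on products of $2\times2$ matrices. No such description is available when cells meet in infinite sets, and it is then not even evident that a nonconstant harmonic function is nonconstant on every cell.

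In this paper, we solve the attainment problem affirmatively for all but finitely many of the $4N$-carpets. This is the family of fractals that begins with the octacarpet; see \cite{CHHOR} for their resistance scaling and \cite{CQW} for the construction of Brownian motion. For large $N$ and every nonconstant $\bfh$ that is harmonic away from three vertices, we prove (Theorem~\ref{th:main}) that
\begin{itemize}
\item $\rho_\bfh$ and $\sd_\bfh$ are comparable, and both are quasisymmetric to the Euclidean distance;
\item $\mu_{\la\bfh\ra}$ is doubling, and the heat kernel on $L^2(K,\mu_{\la\bfh\ra})$ has two-sided Gaussian bounds in terms of $\rho_\bfh$.
\end{itemize}
We know of no earlier example of an infinitely ramified self-similar subset of Euclidean space whose Brownian motion has walk dimension greater than $2$ and admits such a time change. Laakso's spaces \cite{La} and the thin Loewner carpets of Cheeger and Eriksson-Bique \cite{CE} also carry Gaussian diffusions, but they are designed to satisfy a Poincar\'e inequality. Here the diffusion is given, and the distance has to be recovered from it. The result contrasts with the recent negative solution of the parallel problem for the Ahlfors regular conformal dimension of the square Sierpinski carpet \cite{CJQ,WWZ}. In those papers, a lower bound for the oscillation of a potential along curves is derived from attainment, on the way to a contradiction. We prove such a bound directly and derive attainment from it.

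The proof consists of two estimates for a harmonic function $u$. The first (Theorem~\ref{th:doubling}) says that the oscillation of $u$ drops by a factor of at most $\exp(CN^2)$ from a cell to any of its children. We join the child to a region where $|u|$ is large by three disjoint tubes. By planarity, for each threshold $T$, there is a tube in which the region $\{|u|<T\}$ ends with only one sign. That tube must contain many marked points at which $|u|$ is comparable to $T$, and this limits the number of dyadic thresholds. The use of the nonplanarity of $K_{3,3}$ goes back to Tutte's theorem on harmonic embeddings \cite{Tu}. For other links between planar topology and the growth of harmonic functions, see \cite{NPS,BCG}.

The second estimate (Theorem~\ref{th:curve}) says that $u$ cannot be nearly constant on a curve that crosses a cell. Each cell is a ring, and a curve passes along one side of it. If $u$ is constant on the curve, then almost no current flows along that side, and Ohm's law forces the other side to carry almost no current either. This makes the oscillation on some child smaller by a factor $\exp(-cN^2\log N)$, which contradicts the first estimate when $N$ is large.

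In Section~2, we fix the setting and state the results. Section~3 contains geometric facts and energy estimates that are uniform in $N$. The two estimates above are proved in Sections~4 and 5, and the main theorem in Section~6.

\section{Framework and results}

Let $N\ge2$ and $n=4N$. For $j\in\Z/n\Z$, set
\[
p_j=\exp(2\pi j\sqrt{-1}/n),\qquad \psi_j(z)=p_j+\beta(z-p_j),\qquad \beta=\frac1{1+\cot(\pi/n)}.
\]
The \emph{$4N$-carpet} is the nonempty compact set $K\subset\mathbb C$ with $K=\bigcup_j\psi_j(K)$. It lies in the regular polygon $P$ with vertices $p_j$, and it is connected and locally arcwise connected \cite[Section~1.6]{Ki01}. The trace $L_j=K\cap[p_j,p_{j+1}]$ of $K$ on a side of $P$ is a Cantor set.

For a word $w=w_1\cdots w_k$, we write $\psi_w=\psi_{w_1}\circ\cdots\circ\psi_{w_k}$ and call $K_w=\psi_w(K)$ a \emph{cell of level $k$}. The cells $K_{wj}$ are its \emph{children}. Two distinct cells of the same level are either disjoint or meet in a common set $\psi_w(L_i)$. Such an intersection is called a \emph{port} of each of the two cells. Let $G_k$ be the graph whose vertices are the cells of level $k$ and whose edges are their ports. For a cell $A$ of level $k$, let $A^{(l)}$ be the union of the cells at distance at most $l$ from $A$ in $G_k$. We say that a continuous curve \emph{crosses} $A$ if some subcurve lies in $A$ and joins two different ports of $A$. The oscillation $\sup_Ef-\inf_Ef$ is denoted by $\osc_Ef$.

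Let $(\cE,\cF)$ be a regular Dirichlet form on the $L^2$ space of the Hausdorff measure of $K$, and write $\cE(f)=\cE(f,f)$. We assume the following conditions.
\begin{enumerate}
\item[(A1)] $\cF\subset C(K)$, and $(\osc_Kf)^2$ is bounded by a constant multiple of $\cE(f)$ for $f\in\cF$.
\item[(A2)] $\cF=\{f\in C(K)\mid f\circ\psi_j\in\cF\text{ for all }j\}$, and there is $r\in(0,1)$ such that $\cE(f)=r^{-1}\sum_j\cE(f\circ\psi_j)$ for $f\in\cF$.
\item[(A3)] $(\cE,\cF)$ is invariant under the rotations of $P$.
\end{enumerate}
Such a form exists for every $N\ge2$. Indeed, $K$ is a perfect polygon carpet in the sense of Cao, Qiu and Wang, and \cite[Theorem~1]{CQW} gives a form satisfying (A1) and (A2). Its domain is defined by graph energies and is invariant under rotations, so (A3) can be arranged by averaging. We do not need uniqueness of the form. By (A2), the form is strong local and $\cF$ contains the constants. Energy measures are normalized by $\mu_{\la f\ra}(K)=2\cE(f)$.

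Let $V_0$ be any set of three vertices of $P$. We call its elements \emph{poles}. The space of harmonic functions is the 3-dimensional space
\[
\cH=\{u\in\cF\mid \cE(u,f)=0\text{ for all }f\in\cF\text{ with }f|_{V_0}=0\}.
\]
For $\bfh=(h_1,\dots,h_d)\in\cH^d$, let $\mu_{\la\bfh\ra}=\sum_i\mu_{\la h_i\ra}$, and define $\sd_\bfh$ as in the Introduction. For a curve $\gamma$ in $K$, let $\ell_\bfh(\gamma)$ be the Euclidean length of $\bfh\circ\gamma$. The geodesic distance is
\[
\rho_\bfh(x,y)=\inf\{\ell_\bfh(\gamma)\mid \gamma\text{ is a continuous curve in $K$ from $x$ to $y$}\}.
\]
A metric $\rho$ on $K$ is \emph{quasisymmetric} to the Euclidean one if, for some homeomorphism $\eta$ of $[0,\infty)$, we have $\rho(x,y)/\rho(x,z)\le\eta(|x-y|/|x-z|)$ whenever $x\ne z$.

\begin{thm}\label{th:main}
There exists $N_0$ with the following property. Let $N\ge N_0$, suppose {\rm(A1)--(A3)}, and let $\bfh\in\cH^d$ be nonconstant, where $d\ge1$. Then there is $c_1\ge1$ such that the following hold.
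\begin{enumerate}
\item $\rho_\bfh\le\sd_\bfh\le c_1\rho_\bfh$. Both are metrics quasisymmetric to the Euclidean one.
\item The function $V(x,s)=\mu_{\la\bfh\ra}(\{y\mid\rho_\bfh(x,y)<s\})$ satisfies $0<V(x,2s)\le c_1V(x,s)$ for all $x\in K$ and $s>0$.
\item $(\cE,\cF)$ is a strong local regular Dirichlet form on $L^2(K,\mu_{\la\bfh\ra})$. It has a continuous heat kernel such that, for all $t>0$ and $x,y\in K$,
\[
\frac{c_1^{-1}}{V(x,\sqrt t)}\exp\Bigl(-\frac{c_1\rho_\bfh(x,y)^2}{t}\Bigr)\le p_t(x,y)\le
\frac{c_1}{V(x,\sqrt t)}\exp\Bigl(-\frac{\rho_\bfh(x,y)^2}{c_1t}\Bigr).
\]
\end{enumerate}
\end{thm}

By (A1), every point has positive capacity. Hence every finite measure of full support is an admissible time change in the sense of \cite{KM}, and we obtain the following.

\begin{cor}
For $N\ge N_0$, Brownian motion on the $4N$-carpet attains its conformal walk dimension.
\end{cor}

Theorem~\ref{th:main} will be deduced from the next two results. In both, we suppose (A1)--(A3). The constants $C_1$ and $C_2$, and the required lower bounds on $N$, are absolute.

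\begin{thm}\label{th:doubling}
Let $N$ be sufficiently large. If $u\in\cH$, $W$ is a cell of level at least $1$, and $W'$ is a child of $W$, then
\[
\osc_{W^{(1)}}u\le\exp(C_1n^2)\osc_{W'}u.
\]
\end{thm}

\begin{thm}\label{th:curve}
Let $N$ be sufficiently large. If $u\in\cH$ and a curve $\gamma$ crosses a cell $W$ of level at least $1$, then
\[
\osc_Wu\le\exp(C_2n^2)\osc_\gamma u.
\]
\end{thm}

\begin{remark}
\begin{enumerate}
\item With respect to the Hausdorff measure and the Euclidean distance, the walk dimension is $\log(n/r)/\log(1/\beta)$. By Lemma~\ref{lem:r} below, $n/r\ge2N(2N-3)$, whereas $\beta^{-2}\sim16N^2/\pi^2$. Thus the walk dimension exceeds $2$ for large $N$.
\item The proof of Theorem~\ref{th:curve} gains only a factor $\log N$ in the exponent. The resulting $N_0$ is very large, and we have not estimated it. In particular, the case of the octacarpet ($N=2$) is not settled here.
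\item We prove that $\rho_\bfh$ and $\sd_\bfh$ are comparable, which is all that the heat kernel bounds require. We do not prove that they are equal.
\end{enumerate}
\end{remark}

\section{Preliminary estimates}

In Sections~3--5, $C$ and $c$ denote positive absolute constants whose values may change from line to line. In particular, they do not depend on $N$. We assume that $N$ exceeds a suitable absolute constant, and $u$ always denotes an element of $\cH$. The word \emph{path} refers to a graph, and \emph{curve} to a continuous map into $K$.

We first describe the graphs $G_k$. The polygons $\psi_j(P)$ and $\psi_{j+1}(P)$ share a side, the other pairs are disjoint, and
\[
K_j\cap K_{j+1}=\psi_j(L_{j+N})=\psi_{j+1}(L_{j-N}),\qquad L_j=\psi_j(L_j)\cup\psi_{j+1}(L_j).
\]
By induction, the ports of $K_{wj}$ are the sets $\psi_{wj}(L_i)$ with $i=j+N$, with $i=j-1-N$, and with $i\in\{j-1,j\}$ if $\psi_w(L_i)$ is a port of $K_w$. Thus a cell of positive level has two or three ports. They are disjoint, and their indices differ by at least $N$ modulo $n$.

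The children of a cell form a cycle of length $n$. Each port of level $k$ splits into two ports of level $k+1$, which join two such cycles by a pair of disjoint edges. The four endpoints of these edges form a 4-cycle, which we call a \emph{junction}. A cell has three ports exactly when it belongs to a junction. Distinct junctions are at distance at least $N-1$ in $G_{k+1}$. A pole $p_j$ belongs to just one cell of each positive level, namely $K_{j\cdots j}$. This cell has two ports and is at distance at least $N$ from every junction.

A cell of positive level is called \emph{plain} if it has exactly two ports and contains no pole. Let $A$ be any cell of positive level. Its plain children form two or three paths, which we call the \emph{wires} of $A$. Each wire has at least $N-2$ cells. If $A$ is plain, then it has two wires, with $2N-3$ and $2N-1$ cells.

\begin{lem}\label{lem:cross}
Let $A$ be a cell of positive level and $\gamma$ a curve.
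\begin{enumerate}
\item If $\gamma$ crosses $A$, then it crosses every cell of some wire of $A$.
\item If $l\ge1$ and $\gamma$ meets both $A^{(l-1)}$ and $K\setminus A^{(l)}$, then it crosses a cell at distance exactly $l$ from $A$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Unroll the cycle of children of $A$ into an infinite chain, which is a covering space of $A$. Lift a subcurve that joins two ports of $A$. The children lying strictly between its endpoints include a full wire. Each of them separates the chain, so each is crossed.

(ii) We may suppose that $\gamma$ starts in $A^{(l-1)}$ and ends outside $A^{(l)}$. At its last visit to $A^{(l-1)}$, it enters a cell at distance $l$ through one port. It must leave that cell through another port.
\end{proof}

Multiplying $\cE$ by a constant does not affect our assertions. We normalize it so that the best constant in (A1) is $1$. For a union $U$ of cells of level $k$, set $\cE_U(f)=r^{-k}\sum_{K_w\subset U}\cE(f\circ\psi_w)$. If $x$ and $y$ lie in a path of $l$ cells of $U$, then (A1) and the Schwarz inequality give
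\begin{equation}\label{eq:osc}
|f(x)-f(y)|^2\le l\,r^k\cE_U(f).
\end{equation}
By (A2), $\mu_{\la f\ra}=r^{-k}\sum_w(\psi_w)_*\mu_{\la f\circ\psi_w\ra}$, where $w$ runs over the words of length $k$. Hence
\begin{equation}\label{eq:meas}
2\cE_U(f)\le\mu_{\la f\ra}(U).
\end{equation}
The ports that join a cell of $U$ to a cell not in $U$ are called the \emph{outer ports} of $U$.

We also use the following standard fact. If $D\subset K$ is open and $f\in\cF$ vanishes on $\partial D$, then
\begin{equation}\label{eq:cut}
f\bfone_D\in\cF\quad\text{and}\quad\mu_{\la f\bfone_D\ra}=\bfone_D\,\mu_{\la f\ra}.
\end{equation}
See \cite[Lemmas~3.1 and 3.7]{Hi}, whose proofs apply to any strong local regular form with $\cF\subset C(K)$.

\begin{lem}\label{lem:cacc}
\begin{enumerate}
\item Let $D\subset K$ be open, $t\in\R$, and $\varphi\in\cF$. Suppose that $\varphi(u-t)$ vanishes on $\partial D$ and on $D\cap V_0$. Then $g=\varphi(u-t)\bfone_D$ belongs to $\cF$, and
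\[
\cE(g)\le\cE(\varphi)\sup_{D\cap\supp\varphi}(u-t)^2.
\]
\item Every component of $\{u>t\}$ or of $\{u\ge t\}$ contains a pole. In particular, if a union $U$ of cells of the same level contains no pole, then $u|_U$ attains its maximum and minimum on the outer ports of $U$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) By \eqref{eq:cut} and the Leibniz rule,
\[
\cE(g)=\cE(u,\varphi g)+\frac12\int_D(u-t)^2\,d\mu_{\la\varphi\ra}.
\]
The first term is zero because $\varphi g$ vanishes on $V_0$.

(ii) Suppose that a component $D$ of $\{u>t\}$ contains no pole. By (i) with $\varphi=1$, the function $(u-t)\bfone_D$ is constant. This is impossible, since it is positive on $D$ and zero on $V_0$. Next, let $u(x)\ge t$. For $t'<t$, take the closure of the component of $\{u>t'\}$ containing $x$. As $t'\uparrow t$, these continua decrease to a continuum in $\{u\ge t\}$ that contains $x$ and a pole. The last assertion follows by taking $t$ to be the maximum on the outer ports, and then replacing $u$ by $-u$.
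\end{proof}

Let $\chi$ minimize $\cE$ among the functions that equal $0$ on $L_0$ and $1$ on $L_{2N-1}$, and set $e_0=\cE(\chi)>0$. By (A3), each cell with two ports carries a copy of $\chi$ that equals $0$ on one port and $1$ on the other. Consider a path of $l$ such cells of level $k$. By stacking copies of $\chi/l$, we obtain a function that increases from $0$ to $1$ along the path and has energy
\begin{equation}\label{eq:ramp}
e_0/(l\,r^k).
\end{equation}

\begin{lem}\label{lem:r}
We have $1/(2N+1)\le r\le2/(2N-3)$ and $e_0\le C$.
\end{lem}

\begin{proof}
Any two points of $K$ lie in a path of at most $2N+1$ cells of level $1$. By \eqref{eq:osc} and the normalization, $1\le(2N+1)r$.

Next, consider the function that equals $0$ on $K_0\cup K_1$, equals $1$ on $K_{2N-1}\cup K_{2N}$, and is given by \eqref{eq:ramp} on the two remaining paths. It competes with $\chi$. Therefore
\[
e_0\le\frac{e_0}r\Bigl(\frac1{2N-3}+\frac1{2N-1}\Bigr),
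\]
which gives the upper bound for $r$.

Finally, let $R$ be the supremum of $|f(x)-f(y)|^2/\cE(f)$ over nonconstant $f\in\cF$, $x\in L_0$, and $y\in L_{2N-1}$. In a path of level $1$ as above, each intermediate cell is traversed from one port to the other. The Schwarz inequality therefore gives
\[
1\le(2N-1)rR+2r\le3R+\tfrac12.
\]
Thus $R\ge1/6$, and there are $f\in\cF$, $x\in L_0$, and $y\in L_{2N-1}$ with $f(x)=0$, $f(y)=1$, and $\cE(f)\le7$. Each $L_i$ lies in two adjacent cells of level $1$. By \eqref{eq:osc}, $\osc_{L_i}f\le\sqrt{14r}\le1/3$. The function $(0\vee(3f-1))\wedge1$ now shows that $e_0\le63$.
\end{proof}

From now on, let $\lambda=\lfloor N/20\rfloor$.

\begin{lem}\label{lem:cutoff}
Let $k\ge1$.
\begin{enumerate}
\item For each cell $B$ of level $k+1$, there is $\varphi_B\in\cF$ such that $\varphi_B=1$ on $B^{(\lambda)}$, $\supp\varphi_B\subset B^{(4\lambda)}$, and $\cE(\varphi_B)\le Cr^{-k}$.
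\item Let $J$ be a port of level $k$, and let $B$ be a cell of the corresponding junction. Then $B^{(4\lambda)}$ lies in the union of the two cells of level $k$ that contain $J$, and
\[
\osc_Ju\le C\sqrt r\,\osc_{B^{(4\lambda)}}u.
\]
\end{enumerate}
\end{lem}

\begin{proof}
(i) The ball of radius $4\lambda+1$ about $B$ in $G_{k+1}$ meets at most one junction. The distances from $B$ to the cells of that junction take three consecutive values. Hence one of the intervals $(\lambda,2\lambda]$ and $(3\lambda,4\lambda]$ contains none of these values. The cells whose distance from $B$ lies in that interval form at most four paths, each consisting of $\lambda$ cells with two ports and leading away from $B$. Let $\varphi_B$ decrease from $1$ to $0$ along these paths. By \eqref{eq:ramp} and Lemma~\ref{lem:r}, its energy is at most $4e_0/(\lambda r^{k+1})\le Cr^{-k}$.

(ii) The set $B^{(4\lambda)}$ reaches neither another junction nor a pole. Apply Lemma~\ref{lem:cacc}~(i) with $D=K$, $\varphi=\varphi_B$, and $t\in u(B)$. The port $J$ lies in two adjacent cells of level $k+1$ on which $\varphi_B=1$. By \eqref{eq:osc},
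\[
(\osc_Ju)^2\le2r^{k+1}\cE(\varphi_B(u-t))\le Cr\,(\osc_{B^{(4\lambda)}}u)^2.\qedhere
\]
\end{proof}

We next introduce currents. Let $U$ be a connected union of cells of level $k$ that contains no pole, and let $J_1,\dots,J_s$ be its outer ports, where $s\ge2$. We regard $\cE_U$ as a form on the continuous functions on $U$ that have finite energy on each cell. Such a function extends by zero to an element of $\cF$ if it vanishes on the outer ports. Thus $u|_U$ is $\cE_U$-orthogonal to all functions that vanish there.

Let $\chi_i$ minimize $\cE_U$ among the functions that equal $1$ on $J_i$ and $0$ on the other outer ports. Set
\[
e_i=\cE_U(\chi_i),\qquad\Phi_i=\cE_U(u,\chi_i).
\]
We call $\Phi_i$ the \emph{current} through $J_i$. It does not change if $\chi_i$ is replaced by another function with the same values on the outer ports.

\begin{lem}\label{lem:ohm}
\begin{enumerate}
\item $|\Phi_i|\le e_i\osc_Uu$.
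\item Suppose that $\osc_{J_i}u\le\delta$ for all $i$, and that any two cells of $U$ lie in a path of at most $l$ cells of $U$. Then
\[
\osc_Uu\le\delta+l\,r^k\sum_{i=1}^s(|\Phi_i|+\delta e_i).
\]
\end{enumerate}
\end{lem}

\begin{proof}
By the Markov property, $\chi_i$ also minimizes $\cE_U$ among the functions that are at least $1$ on $J_i$ and at most $0$ on the other outer ports. Hence $\cE_U(f,\chi_i)\ge0$ whenever $f\ge0$ on $J_i$ and $f\le0$ on the other outer ports. Taking $f=a(2\chi_i-1)\pm v$, we obtain
\begin{equation}\label{eq:flux}
|\cE_U(v,\chi_i)|\le2ae_i\quad\text{if $|v|\le a$ on the outer ports.}
\end{equation}
This proves (i).

For (ii), choose $t_i$ with $|u-t_i|\le\delta/2$ on $J_i$, and let $\tilde u=\sum_it_i\chi_i$. The function $u-\tilde u$ minimizes $\cE_U$ for its values on the outer ports. By the Markov property, $|u-\tilde u|\le\delta/2$ on $U$. By \eqref{eq:flux}, $|\cE_U(\tilde u,\chi_i)|\le|\Phi_i|+\delta e_i$. Since $\sum_i\chi_i=1$, we have
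\[
\cE_U(\tilde u)=\sum_i(t_i-t_1)\cE_U(\tilde u,\chi_i)\le(\osc_U\tilde u)\sum_i(|\Phi_i|+\delta e_i).
\]
The assertion follows from $(\osc_U\tilde u)^2\le l\,r^k\cE_U(\tilde u)$.
\end{proof}

If $U$ is a plain cell of level $k$, then $e_1=e_2=e_0r^{-k}$ and $\Phi_1=-\Phi_2$. After choosing a direction, we may therefore speak of the current through the cell. Two adjacent plain cells carry the same current, as we see by testing $u$ against a function that equals $1$ on their common port and vanishes outside their union. Thus each wire carries a well-defined current. The current through a plain cell is the sum of the currents through its two wires. To see this, use a test function that is nonconstant on just one cell of each wire and constant on all other children.

\section{Proof of Theorem~\ref{th:doubling}}

Let $m\ge1$ be the level of $W$, and fix $T_0>\osc_{W'}u$. After adding a constant, we may assume that $|u|<T_0$ on $W'$. It suffices to prove that $|u|\le\exp(Cn^2)T_0$ on $W^{(1)}$.

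In Steps~1--4, we treat a point $x\in W^{(1)}$ that does not belong to $Z^{(2)}$ for any cell $Z$ of level $m+1$ containing a pole. Let $T_0<T_1<|u(x)|$. We shall show that $T_1\le\exp(Cn^2)T_0$.

\smallskip
(Step 1) \emph{Three disjoint paths.}
By Lemma~\ref{lem:cacc}~(ii), there is a curve $\Gamma$ in $\{|u|>T_1\}$ from $x$ to a pole. This curve crosses at least two cells of level $m+1$ contained in $W^{(2)}$. Indeed, if $\Gamma$ leaves $W^{(2)}$, then it crosses a cell of level $m$ in $W^{(2)}$ by Lemma~\ref{lem:cross}~(ii), and we apply Lemma~\ref{lem:cross}~(i). If $\Gamma$ stays in $W^{(2)}$, we apply Lemma~\ref{lem:cross}~(ii), with $l=1,2$, to the cell of level $m+1$ that contains the endpoint of $\Gamma$.

Let $G'$ and $G$ be the subgraphs of $G_{m+1}$ and $G_{m+2}$, respectively, induced by the cells in $W^{(2)}$. The graph $G$ has at most $10n^2$ vertices. Let $X$ be the set of plain children of $W'$, and let $Y$ be the set of plain cells in $G$ that are crossed by $\Gamma$. These sets are disjoint. By Lemma~\ref{lem:cross}~(i), $Y$ contains a full wire of each of two different vertices of $G'$.

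We claim that deleting two vertices from $G$ cannot destroy all paths from $X$ to $Y$. The graph $G'$ is a connected union of cycles joined by pairs of disjoint edges. It therefore remains connected after the deletion of one vertex or one edge. The graph $G$ is obtained from $G'$ by replacing each vertex with a cycle and each edge with a pair of disjoint edges.

Suppose first that the deleted vertices have different parents. Then every cycle remains connected, and at most one pair loses both of its edges. The remaining graph is connected and meets both $X$ and $Y$.

Suppose next that they have the same parent $A$. The children of the other vertices of $G'$ form a connected subgraph $G''$ that meets $Y$. If $A\ne W'$, then $G''$ contains $X$. If $A=W'$, consider the four children of $W'$ that meet the two ports joining $W'$ to its siblings. Each of them has a neighbor in $G''$ and a neighbor in $X$. This gives four disjoint edges in the cycle of $W'$, each linking $X$ to $G''$, and at least one of them survives. The claim is proved.

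By Menger's theorem, $G$ contains three vertex-disjoint paths $\pi_1,\pi_2,\pi_3$ from $X$ to $Y$.

\smallskip
(Step 2) \emph{Tubes and marked points.}
Take the union of the cells of $\pi_i$, and remove the poles and all ports of these cells that are not edges of $\pi_i$. We call the resulting set $O_i$. The sets $O_1,O_2,O_3$ are open in $K$ and pairwise disjoint.

Write $W'=K_w$. The open disk $\Delta=\psi_w(\{|z|<1-2\beta\})$ is disjoint from $K$. If the first cell of $\pi_i$ is $K_{wj}$, set
\[
\xi_i=\psi_{wj}(p_{j+2N})=\psi_w((1-2\beta)p_j)\in\partial\Delta.
\]
The last cell of $\pi_i$ is plain and is crossed by $\Gamma$. Hence $\Gamma$ meets the port that forms the last edge of $\pi_i$.

We now choose a path $B_0,\dots,B_s$ of children of the cells of $\pi_i$. It starts at the child of $K_{wj}$ with index $j+2N$, which contains $\xi_i$, and follows its wire to the first edge of $\pi_i$. In each intermediate cell of $\pi_i$, it goes from the entrance port to the exit port along an arc of the cycle that avoids the third port or the pole, if there is one. It ends at a cell that contains a point of $\Gamma$ on the last edge of $\pi_i$. Every $B_l$ is at distance at least $N-1$ from the cells of level $m+3$ that meet a removed port or pole. Therefore
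\begin{equation}\label{eq:safe}
B_l^{(4\lambda)}\subset O_i,\qquad l=0,\dots,s.
\end{equation}

Let $\sigma_i$ be a curve from $\xi_i$ to $\Gamma$ that consists of successive pieces in $B_0,\dots,B_s$. We mark the initial point $x_l$ of the $l$th piece, so that $x_0=\xi_i$. Counted with multiplicity, the three curves carry at most $10n^3$ marked points in total.

\smallskip
(Step 3) \emph{The use of planarity.}
Let $2T_0<T\le T_1$, and let $D_i$ be the component of $O_i\cap\{|u|<T\}$ that contains $\xi_i$. Then $|u|=T$ on $O_i\cap\partial D_i$. We claim that, for some $i$, the function $u$ takes only one of the values $\pm T$ on $O_i\cap\partial D_i$.

Suppose that this is false. By local arcwise connectedness, for each $i$ and each sign, there is a curve $\tau_i^\pm$ from $\xi_i$ to a point $y_i^\pm\in O_i$ with $u(y_i^\pm)=\pm T$, which lies in $D_i$ except for its endpoint.

Let $A_+$ be the union of the components of $\{u\ge T\}$ that contain $y_1^+,y_2^+,y_3^+$. Define $A_-$ in the same way, using $\{u\le-T\}$. Each of these components contains a pole by Lemma~\ref{lem:cacc}~(ii). There are only three poles. Hence at most one of $A_+$ and $A_-$ is disconnected, and then it has exactly two components. In that case, we add to it an arc that joins their poles outside the closed unit disk. Finally, let $A_0$ be the union of the three radii of $\Delta$ that end at $\xi_1,\xi_2,\xi_3$.

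The sets $A_0,A_+,A_-$ are pairwise disjoint continua. The three sets $\tau_i^+\cup\tau_i^-$ are also pairwise disjoint, and the $i$th one meets $A_0,A_+,A_-$ exactly at $\xi_i,y_i^+,y_i^-$, respectively. Replace $A_\pm$ by small connected polygonal neighborhoods, and stop the curves $\tau_i^\pm$ when they first reach them. We obtain a $K_{3,3}$ minor in the plane, which is impossible. This proves the claim.

\smallskip
(Step 4) \emph{Counting thresholds.}
Fix $T$ and take $i$ as in Step~3. Changing the sign of $u$ if necessary, we assume that $u=T$ on $O_i\cap\partial D_i$. The curve $\sigma_i$ ends in $\{|u|>T\}$. Let $z$ be its first point with $|u(z)|=T$, and suppose that $z$ is first reached during the $l$th piece. Then $x_0,\dots,x_l\in D_i$ and $z\in B_l\cap\partial D_i$.

By \eqref{eq:safe}, Lemma~\ref{lem:cacc}~(i) applies to $g=\varphi_{B_l}(u-T)\bfone_{D_i}$. It gives $\cE(g)\le CT^2r^{-(m+2)}$. If $0\le l'\le l$ and $l-l'\le\lambda$, then \eqref{eq:osc} yields
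\[
(T-u(x_{l'}))^2=(g(x_{l'})-g(z))^2\le(l-l'+1)r^{m+3}\cE(g)\le C(l-l'+1)rT^2.
\]
Recall that $r\le C/n$. There is thus an integer $q\ge cn$ such that
\begin{equation}\label{eq:window}
T/2\le|u(x_{l'})|<T\qquad\text{whenever }l'\ge0\text{ and }0\le l-l'<q.
\end{equation}
Since $|u(x_0)|<T_0<T/2$, we must have $l\ge q$. Consequently, at least $cn$ marked points satisfy the inequalities in \eqref{eq:window}.

Apply this to $T=2^aT_0$ for every integer $a\ge2$ with $2^aT_0\le T_1$. The intervals $[T/2,T)$ are disjoint, so there are at most $10n^3/(cn)$ such integers. Hence $T_1\le\exp(Cn^2)T_0$, as required.

\smallskip
(Step 5) \emph{Points near a pole.}
Let $T=\exp(Cn^2)T_0$ be the bound obtained so far. Let $Z$ be the cell of level $m+1$ that contains a pole $p$, and suppose that $Z^{(2)}$ meets $W^{(1)}$. The set $Z^{(3)}$ lies in the parent of $Z$ and avoids its ports. Hence $Z^{(3)}\subset W^{(1)}$. The two cells at distance $3$ from $Z$ are plain. By Steps~1--4 and continuity, $|u|\le T$ on them.

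Let $\varphi$ equal $1$ on $Z^{(2)}$, decrease to $0$ across these two cells, and vanish elsewhere. By Lemma~\ref{lem:ohm}~(i), $|\cE(u,\varphi)|\le CTr^{-(m+1)}$. The function $f=(u-T)^+\bfone_{Z^{(2)}}$ belongs to $\cF$, and $f-f(p)\varphi$ vanishes on $V_0$. Therefore $\cE(f)=\cE(u,f)=f(p)\cE(u,\varphi)$. By \eqref{eq:osc},
\[
(\max f)^2\le5r^{m+1}\cE(f)\le CT\max f.
\]
Thus $u\le CT$ on $Z^{(2)}$. The same argument applies to $-u$, and the proof is complete.\qed

\section{Proof of Theorem~\ref{th:curve}}

Set $\omega=\osc_\gamma u$. By Lemma~\ref{lem:cross}~(i), $\gamma$ crosses every cell of a wire $A_1,\dots,A_M$ of $W$, where $M\ge N-2$. Let $k$ be the level of these cells, and write
\[
a_j=\osc_{A_j}u,\qquad J_j=A_j\cap A_{j+1}.
\]
Throughout this section, we multiply energies and currents by $r^k$. Thus a cell of level $k$ has resistance scale $1$, and its children have resistance scale $r$, which is comparable to $1/n$. Let $\Phi$ be the common current through the cells $A_j$. By Lemma~\ref{lem:ohm}~(i),
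\begin{equation}\label{eq:Phi}
|\Phi|\le Ca_j\qquad\text{for all }j.
\end{equation}

We shall use the following observation twice. If $\gamma$ crosses a plain cell $A$ with ports $J$ and $J'$, then both ports meet $\gamma$. Hence Lemma~\ref{lem:cacc}~(ii) gives
\begin{equation}\label{eq:crossed}
\osc_Au\le\omega+\osc_Ju+\osc_{J'}u.
\end{equation}

\smallskip
(Step 1) \emph{The middle of a wire.}
Fix $j$, and consider one of the two wires of $A_j$. Let $\Psi$ be its current, and let $b_1,b_2,\dots$ be the oscillations of $u$ on its successive cells. The wire has an odd number of cells. Its central cell has at least $N-2$ cells on each side, and we denote the oscillation on the central cell by $b_*$.

Suppose that the $i$th cell is not at an end of the wire, and put $\bar b_i=\max\{b_{i-1},b_i,b_{i+1}\}$. By Lemma~\ref{lem:cutoff}~(ii), the oscillation of $u$ on each of its ports is at most $C\sqrt r\,\bar b_i$. Lemma~\ref{lem:ohm}~(ii) then gives
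\[
b_i\le2r|\Psi|+C\sqrt r\,\bar b_i.
\]
We iterate this inequality $N-2$ times, starting from the central cell. Put $\kappa=n^{-n/10}$. Since $(C\sqrt r)^{N-2}\le\kappa$ for large $N$, we obtain
\begin{equation}\label{eq:mid}
b_*\le4r|\Psi|+\kappa a_j.
\end{equation}

By Lemma~\ref{lem:cross}~(i), $\gamma$ crosses every cell of at least one of the two wires. For that wire, \eqref{eq:crossed} gives $b_i\le\omega+C\sqrt r\,\bar b_i$. The same iteration yields $b_*\le2\omega+\kappa a_j$. By Lemma~\ref{lem:ohm}~(i), the current of that wire is at most $Cn(\omega+\kappa a_j)$ in absolute value. The currents of the two wires add up to $\Phi$. Together with \eqref{eq:mid}, this shows that \emph{both} wires of $A_j$ satisfy
\begin{equation}\label{eq:both}
|\Psi|+b_*\le C\bigl(|\Phi|+n\omega+n\kappa a_j\bigr).
\end{equation}

\smallskip
(Step 2) \emph{The neighborhood of a port.}
Let $1\le j<M$. Four wires issue from the junction at $J_j$, two in $A_j$ and two in $A_{j+1}$. Let $U_j$ consist of this junction and the cells of the four wires that lie strictly between the junction and the central cells.

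The set $U_j$ has four outer ports, each contained in a central cell. The currents through them are, up to sign, the currents of the four wires. Each arm of $U_j$ has at least $N-2$ cells, so the numbers $e_i$ for $U_j$ are at most $C$ by \eqref{eq:ramp}. Any two cells of $U_j$ lie in a path of at most $2N+3$ cells. Lemma~\ref{lem:ohm}~(ii) and \eqref{eq:both} therefore give
\[
\osc_{U_j}u\le C\bigl(|\Phi|+n\omega+n\kappa(a_j+a_{j+1})\bigr).
\]
If $B$ is a cell of the junction, then $B^{(4\lambda)}\subset U_j$. By Lemma~\ref{lem:cutoff}~(ii),
\begin{equation}\label{eq:port}
\osc_{J_j}u\le C\sqrt r\,\bigl(|\Phi|+n\omega+n\kappa(a_j+a_{j+1})\bigr).
\end{equation}

\smallskip
(Step 3) \emph{Iteration along the wire of $W$.}
Let $1<j<M$, and put $\bar a_j=\max\{a_{j-1},a_j,a_{j+1}\}$. We apply \eqref{eq:crossed} to $A_j$, and then use \eqref{eq:port} and \eqref{eq:Phi}. This gives
\[
a_j\le Cn\omega+C\sqrt r\,a_j+Cn\kappa\,\bar a_j.
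\]
For large $N$, the second term on the right-hand side can be absorbed, and we obtain
\[
a_j\le Cn\omega+n^{-n/11}\,\bar a_j.
\]
Starting from $j_0=\lceil M/2\rceil$, we can iterate this inequality at least $n/9$ times. Hence
\[
a_{j_0}\le Cn\omega+n^{-n^2/99}\osc_Wu.
\]
On the other hand, $A_{j_0}$ is a child of $W$. By Theorem~\ref{th:doubling},
\[
\osc_Wu\le\exp(C_1n^2)\,a_{j_0}\le Cn\exp(C_1n^2)\,\omega+\exp\Bigl(C_1n^2-\frac{n^2\log n}{99}\Bigr)\osc_Wu.
\]
The last coefficient is at most $1/2$ for large $N$, and the theorem follows.\qed

\section{Proof of Theorem~\ref{th:main}}

Fix $N$ so large that Theorems~\ref{th:doubling} and \ref{th:curve} hold. In this section, constants may depend on $N$, the form, and $\bfh$. We write $a\asymp b$ if $a/b$ is bounded above and below by such positive constants. Set $\mu=\mu_{\la\bfh\ra}$ and, for a cell $A$,
\[
\theta(A)=\max_i\osc_Ah_i.
\]
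By Theorem~\ref{th:doubling}, $\theta(A)>0$ for every $A$. The same theorem gives
\begin{equation}\label{eq:comp}
\theta(A)\asymp\theta(A')\quad\text{if $A'$ is a neighbor or a child of $A$.}
\end{equation}
For $A=K$, this follows by comparing the cells of level $1$ around their cycle.

\begin{lem}\label{lem:cells}
Let $A$ be a cell of level $k$.
\begin{enumerate}
\item $\mu(A)\asymp r^{-k}\theta(A)^2$.
\item If $A'\subset A$ is a cell of level $k+j$, then $\theta(A')\le Cr^{j/2}\theta(A)$.
\item If $x\in A$ and $y\in A^{(1)}$, then $\sd_\bfh(x,y)\le C\theta(A)$.
\item If $x\in A$ and $y\notin A^{(1)}$, then $\sd_\bfh(x,y)\wedge\rho_\bfh(x,y)\ge c\,\theta(A)$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The lower bound follows from \eqref{eq:osc} and \eqref{eq:meas}. For the upper bound, we may assume by \eqref{eq:comp} that $k\ge2$. Then $A^{(4\lambda)}$ contains at most one pole. Let $t$ be the value of $h_i$ at this pole, or any value of $h_i$ on $A$ if there is no such pole. By Lemmas~\ref{lem:cacc}~(i) and \ref{lem:cutoff}~(i),
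\[
\mu_{\la h_i\ra}(A)\le2\cE(\varphi_A(h_i-t))\le Cr^{-k}(\osc_{A^{(4\lambda)}}h_i)^2.
\]
By \eqref{eq:comp}, this is at most $Cr^{-k}\theta(A)^2$.

(ii) This follows from (i) and $\mu(A')\le\mu(A)$.

(iii) Let $\mu_{\la f\ra}\le\mu$. By \eqref{eq:osc}, \eqref{eq:meas}, (i), and \eqref{eq:comp},
\[
|f(x)-f(y)|^2\le r^k\mu(A^{(1)})\le C\theta(A)^2.
\]

(iv) Here $k\ge1$. Let $u$ be a component of $\bfh$ with $\osc_Au=\theta(A)$. By Lemma~\ref{lem:cross}~(ii), every curve $\gamma$ from $x$ to $K\setminus A^{(1)}$ crosses a neighbor of $A$. Theorems~\ref{th:doubling} and \ref{th:curve} give
\[
\ell_\bfh(\gamma)\ge\osc_\gamma u\ge c\,\theta(A).
\]
This proves the bound for $\rho_\bfh$.

Next, put $t=c\,\theta(A)/3$, and let $D$ be the component of $\{|u-u(x)|<t\}$ that contains $x$. Since $D$ is arcwise connected, the preceding estimate shows that $D\subset A^{(1)}$. By \eqref{eq:cut}, the function $f=(|u-u(x)|-t)\bfone_D$ belongs to $\cF$ and satisfies $\mu_{\la f\ra}\le\mu_{\la u\ra}\le\mu$. Therefore $\sd_\bfh(x,y)\ge f(y)-f(x)=t$.
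\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
(Step 1) \emph{The distances.}
For $x\in K$, choose cells $K=A_0\supset A_1\supset\cdots$ that contain $x$, with $A_k$ of level $k$. The neighborhoods $A_k^{(1)}$ decrease to $\{x\}$. For $y\ne x$, let $k(y)$ be the largest $k$ with $y\in A_k^{(1)}$. Lemma~\ref{lem:cells}~(iii), (iv) and \eqref{eq:comp} give
\begin{equation}\label{eq:dist}
\sd_\bfh(x,y)\asymp\theta(A_{k(y)})\le C\rho_\bfh(x,y).
\end{equation}

Disjoint cells of level $k$ are at Euclidean distance at least $c\beta^k$. Indeed, if their parents meet, then they form one of finitely many configurations up to similarity, and otherwise we use induction on $k$. Hence $|x-y|\asymp\beta^{k(y)}$. By \eqref{eq:comp} and Lemma~\ref{lem:cells}~(ii),
\[
c^j\le\theta(A_{k+j})/\theta(A_k)\le Cr^{j/2}\qquad(j\ge0).
\]
Together with \eqref{eq:dist}, this shows that $\sd_\bfh$ is a metric that induces the original topology and is quasisymmetric to the Euclidean metric.

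The measure $\mu$ is finite and has full support. By (A1), replacing the Hausdorff measure by $\mu$ gives an equivalent Hilbert norm on $\cF$. Thus $(\cE,\cF)$ is a strong local regular Dirichlet form on $L^2(K,\mu)$, and $\sd_\bfh$ is its intrinsic distance. An intrinsic distance that induces the topology of a compact space is geodesic \cite{St95a}.

For every unit vector $v\in\R^d$, we have $\mu_{\la v\cdot\bfh\ra}\le\mu$. Hence $|\bfh(x)-\bfh(y)|\le\sd_\bfh(x,y)$. Applying this along a $\sd_\bfh$-geodesic, we obtain $\rho_\bfh\le\sd_\bfh$. Together with \eqref{eq:dist}, this proves (i).

\smallskip
(Step 2) \emph{Volume doubling and the Poincar\'e inequality.}
Let $B(x,s)$ denote the open $\sd_\bfh$-ball. Take the largest $k\ge1$ with $c\,\theta(A_k)\ge s$, where $c$ is the constant in Lemma~\ref{lem:cells}~(iv). If there is no such $k$, take $k=0$. By Lemma~\ref{lem:cells} and \eqref{eq:comp}, there is a fixed integer $j$ such that
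\[
\theta(A_k)\le Cs,\qquad A_{k+j}\subset B(x,s/2),\qquad B(x,s)\subset A_k^{(1)}\subset B(x,Cs).
\]
By Lemma~\ref{lem:cells}~(i) and \eqref{eq:comp},
\[
\mu(B(x,s))\le\mu(A_k^{(1)})\le C\mu(A_{k+j})\le C\mu(B(x,s/2)).
\]
In view of (i), this proves (ii).

We also have $\mu(B(x,s))\le Cr^{-k}s^2$. For $f\in\cF$, let $\bar f$ be its $\mu$-average over $B(x,s)$. By \eqref{eq:osc} and \eqref{eq:meas},
\[
\int_{B(x,s)}|f-\bar f|^2\,d\mu\le\mu(B(x,s))\,\bigl(\osc_{A_k^{(1)}}f\bigr)^2\le Cs^2\,\mu_{\la f\ra}(B(x,Cs)).
\]

\smallskip
(Step 3) \emph{The heat kernel.}
We use the following theorem of Sturm \cite{St95b,St96}. Suppose that the intrinsic distance of a strong local regular Dirichlet form is complete and induces the topology. Suppose also that volume doubling and the weak Poincar\'e inequality hold for all balls in this distance. Then the parabolic Harnack inequality holds, and the heat kernel is continuous and has two-sided Gaussian bounds in terms of that distance.

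These hypotheses were verified in Steps~1 and 2. By (i) and (ii), we may replace $\sd_\bfh$ with $\rho_\bfh$ in the resulting bounds. This proves (iii).
\end{proof}

\end{document}
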